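\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title{On the classification of type II blowup for the 1-corotational energy supercritical harmonic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe all finite time singularities of the 1-corotational harmonic heat flow from $\R^d$ to $\mathbb S^d$ for $d\ge7$. Starting from any bounded datum with bounded continuous derivative, a solution which blows up at time $T$ concentrates exactly one copy of the harmonic map $Q$, at a scale
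$$\lambda(t)\sim c\,(T-t)^{\ell/\gamma},\qquad \ell\in\mathbb N^*,\quad \gamma=\gamma(d)\in(1,2].$$
The only exception is $(d,\ell)=(7,1)$, where $\lambda(t)\sim c_*\sqrt{T-t}/|\log(T-t)|$ with a universal constant $c_*$. The known list of blowup rates is therefore complete. We also prove that the rate $\ell=1$ occurs on an open and dense subset of the set of blowup data, and that the rate $\ell$ persists exactly on a $C^1$ manifold of codimension $\ell-1$ near each solution having this rate. The proof combines a monotonicity formula for a nonlinear frequency with a barrier argument.
\end{abstract}

\section{Introduction.}
A map $\Phi:\R^d\times[0,T)\to\mathbb S^d$ evolves by the harmonic heat flow if $\partial_t\Phi=\Delta\Phi+|\nabla\Phi|^2\Phi$. It is called 1-corotational if $\Phi=(\cos u,\frac{x}{|x|}\sin u)$ with $u=u(r,t)$ and $r=|x|$. For such maps the flow reads
\begin{equation}\label{Pb}
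\partial_tu=\partial_r^2u+\frac{d-1}{r}\partial_ru-\frac{d-1}{2r^2}\sin(2u),\qquad u(t=0)=u_0.
\end{equation}
This equation is invariant under $u\mapsto u(r/\lambda,t/\lambda^2)$ and is energy supercritical for $d\ge3$. We take data in the Banach space
$$X=\{u_0\in C^1([0,\infty)):\ u_0(0)=0,\ \|u_0\|_X=\|u_0\|_{L^\infty}+\|u_0'\|_{L^\infty}<\infty\},$$
and write $T=T(u_0)\in(0,\infty]$ for the time at which the gradient blows up. The solution stays smooth for $r>0$, so that $u(T)$ is well defined when $T<\infty$. The blowup is of type I if $\sqrt{T-t}\,\|\partial_ru(t)\|_{L^\infty}$ is bounded, and of type II otherwise.

For $3\le d\le6$, Fan \cite{Fan} found self-similar blowup solutions, and stable ones were obtained in \cite{BDS,AKS}. Du \cite{Du} excluded type II blowup in these dimensions for the problem on a ball.

For $d\ge7$ there is no self-similar blowup, by a theorem of Bizo\'n and Wasserman \cite{BW}. The relevant profile is the stationary solution $Q$ with $Q(0)=0$ and $Q'(0)=1$. Let
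$$\gamma=\tfrac12\big(d-2-\sqrt{d^2-8d+8}\big)\in(1,2],\qquad N=d-2\gamma\ge3 .$$
By \cite{Bie} (see also \cite[Lemma 2.1]{GIN}), there is $a_0=a_0(d)>0$ such that
\begin{equation}\label{Q}
Q'>0,\qquad \frac\pi2-Q(r)\sim a_0r^{-\gamma},\qquad rQ'(r)\sim\gamma a_0r^{-\gamma}\qquad(r\to\infty).
\end{equation}
After the formal analysis of Biernat \cite{Bie}, solutions concentrating at the scale $(T-t)^{\ell/\gamma}$, for any integer $\ell>\gamma/2$, were constructed by Biernat and Seki \cite{BS1} and by Ghoul, Ibrahim and Nguyen \cite{GIN}. The latter authors also showed that their solutions survive small perturbations in high Sobolev norms after an adjustment of $\ell-1$ parameters. In the remaining case $(d,\ell)=(7,1)$, Ghoul \cite{Gh} constructed a stable solution with scale $\sqrt{T-t}/|\log(T-t)|$; see also \cite{BS2}. In the critical dimension $d=2$, we refer to \cite{RS} for quantized rates and to \cite{KM,JK} for classification results in higher equivariance classes.

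The constructions for $d\ge7$ all start from well prepared data. They leave open whether other rates exist, and whether $\ell=1$ is generic, as the numerics of \cite{Bie} suggest. We answer both questions.

\begin{theorem}[Classification of blowup solutions to \eqref{Pb}]\label{T1}
Let $d\ge7$ and $u_0\in X$ with $T=T(u_0)<\infty$. Then there exist $\iota\in\{\pm1\}$, $\ell\in\mathbb N^*$ and $c(u_0)>0$ with the following properties. Set $u^*=u(T)-\iota\frac\pi2$ and
\begin{equation}\label{rate}
\lambda(t)=\begin{cases}c(u_0)\,|T-t|^{\ell/\gamma}&\text{if }(d,\ell)\ne(7,1),\\[1mm]
c_*\dfrac{|T-t|^{1/2}}{\big|\log|T-t|\big|}&\text{if }(d,\ell)=(7,1),\end{cases}
\end{equation}
where, for $d=7$, $c_*=\dfrac{8\sqrt\pi\,a_0}{9J}$ and $J=\displaystyle\int_0^\infty(\pi-2Q-\sin2Q)\,r^2dr$.

\noindent$(i)$ (Profile and speed) As $t\uparrow T$, we have $u(\lambda(t)\,\cdot,t)\to\iota Q$ in $C^\infty_{loc}([0,\infty))$ and
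$$\Big\|u(t)-\iota Q\Big(\frac{\cdot}{\lambda(t)}\Big)-u^*\Big\|_{L^\infty}\to0,\qquad\lambda(t)\|\partial_ru(t)\|_{L^\infty}\to\|Q'\|_{L^\infty}.$$
$(ii)$ (Final profile) With $(a)_\ell=a(a+1)\cdots(a+\ell-1)$,
$$u^*(r)\sim\frac{\iota(-1)^{\ell+1}a_0}{4^\ell(N/2)_\ell}\Big(\frac{\lambda(T-r^2)}{r}\Big)^\gamma\qquad\text{as }r\to0.$$
$(iii)$ (Continuation) There is a unique bounded continuation of $u$ which solves \eqref{Pb} for $r>0$. It defines a smooth map for $t>T$ close to $T$, and $(i)$ holds as $t\downarrow T$, with $Q$ replaced by $\pi-Q$ when $\ell$ is odd.
\end{theorem}

We call $\ell$ the \emph{order} of the blowup. Let $\Bc=\{u_0\in X:T(u_0)<\infty\}$, and let $\Bc_\ell\subset\Bc$ be the set of data of order $\ell$.

\begin{theorem}[Stability and genericity]\label{T2} Let $d\ge7$.

\noindent$(i)$ The set $\Bc_1$ is open in $X$ and dense in $\Bc$.

\noindent$(ii)$ Let $u_0\in\Bc_\ell$ and let $\eps>0$ be small. There is a neighborhood $\mathcal U$ of $u_0$ in $X$ such that the data $\tilde u_0\in\mathcal U$ with $T(\tilde u_0)\le T(u_0)+\eps$ have order at most $\ell$, and those of order $\ell$ among them form a $C^1$ submanifold of codimension $\ell-1$. If $\ell$ is odd, the inequality on $T(\tilde u_0)$ holds throughout $\mathcal U$.

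\noindent$(iii)$ For every $\ell\ge1$, the set $\Bc_\ell$ is nonempty and $\Bc_{\ell+1}\subset\overline{\Bc_\ell}$.
\end{theorem}

\begin{remark}
We assume neither closeness to $Q$, nor finite energy, nor that $u_0$ has values in $[0,\pi]$. For the remainder $q(y,t)=u(\lambda(t)y,t)-\iota Q(y)$ used in \cite{GIN}, Theorem \ref{T1}$(i)$, \eqref{int} below and dominated convergence give $\int_0^{1/\lambda(t)}|\partial_y^kq|^2y^{d-1}dy\to0$ for every integer $k>d/2$. As in \cite{GIN}, stability is meant within the corotational class. Perturbations which break the symmetry are not treated here.
\end{remark}

\begin{remark}
The closest classification results concern $\partial_tu=\Delta u+u^p$ above the Joseph--Lundgren exponent. Matano \cite{Ma} and Mizoguchi \cite{Mi1,Mi2} used intersection numbers and braid groups to show, under additional hypotheses, that radial type II solutions have the rates of Herrero and Vel\'azquez \cite{HV}. Our proof does not count intersections. Lipschitz manifolds of type II solutions near prepared data were built by Collot \cite{Co} for the supercritical wave equation.
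\end{remark}

\noindent- \textbf{Notation.} For real $n$ we write $\Delta_n=\partial_r^2+\frac{n-1}r\partial_r$. We set $\rho(y)=y^{d-1}e^{-y^2/4}$ and $H=L^2((0,\infty),\rho\,dy)$, with norm $\|\cdot\|$ and scalar product $\langle\cdot,\cdot\rangle$. The space $H^1$ is the completion of $C_c^\infty(0,\infty)$ for $\|f\|+\|f'\|$; it contains every $f$ with $f,f',f/y\in H$. We put
$$V=\frac\pi2-Q,\qquad V_a(r)=V(r/\lambda)\ \text{ where }\ a=a_0\lambda^\gamma,\qquad\mu_i=i-\frac\gamma2 .$$

\noindent- \textbf{Strategy of the proof.}

\noindent$(i)$ \emph{Convergence to the equator.} In self-similar variables, the monotonicity formula of Struwe \cite{St}, used as by Giga and Kohn \cite{GK}, shows that a singular solution approaches the equator map. Hardy's inequality makes this map stable for $d\ge7$, a fact which goes back to J\"ager and Kaul \cite{JaK} and was used for the flow by Germain and Rupflin \cite{GR}.

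\noindent$(ii)$ \emph{Monotonicity of a frequency.} We divide Struwe's energy, measured from the equator, by the squared distance to the equator. This is a nonlinear version of Poon's frequency \cite{Po}. It is almost monotone because $\sin v\,(\sin v-v\cos v)\ge0$ for $|v|\le\pi$. This excludes infinite order of vanishing and selects one eigenfunction of the linearized operator.

\noindent$(iii)$ \emph{Matching.} We use the ordered family $(V_a)$ as barriers, in the spirit of the foliation of Hardt and Simon \cite{HS}. A dyadic iteration carries bounds from the parabolic zone down to $r=0$. This justifies the matched asymptotics of \cite{HV,Bie} for every solution.

\noindent$(iv)$ \emph{Invariant manifolds.} Although the equation is singular, the self-similar flow is $C^1$ on $H$. The sets $\Bc_\ell$ come from its strong stable manifolds at the equator, which are analogous to the spectral manifolds of Foias and Saut \cite{FS}.

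\medskip
Section \ref{S2} contains the comparison arguments. In Section \ref{S3} we deduce Theorem \ref{T1} from Proposition \ref{P}, which is proved in Section \ref{S4}. Theorem \ref{T2} is proved in Section \ref{S5}, and the stable manifolds are constructed in Appendix \ref{SA}.

\section{Comparison with stationary solutions.}\label{S2}

\subsection{Structure of the linearized operator.}
If $u$ solves \eqref{Pb} and $j$ is odd, then $v=\pm(j\frac\pi2-u)$ solves
\begin{equation}\label{v}
\partial_tv=\Delta_dv+\frac{d-1}{2r^2}\sin2v .
\end{equation}
Since $\gamma(d-2-\gamma)=d-1$, we have
\begin{equation}\label{conj}
r^\gamma\Big(\Delta_d+\frac{d-1}{r^2}\Big)(r^{-\gamma}g)=\Delta_Ng .
\end{equation}
The renormalized function $w(y,s)=v(ye^{-s/2},-e^{-s})$ satisfies
\begin{equation}\label{w}
\partial_sw=\frac1\rho(\rho w')'+\frac{d-1}{2y^2}\sin2w=-Aw+\frac{d-1}{2y^2}(\sin2w-2w),
\end{equation}
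where $Af=-\rho^{-1}(\rho f')'-(d-1)y^{-2}f$. An integration by parts gives, for $f\in H^1$ and $\beta\in\R$,
\begin{equation}\label{hardy}
\|f'+\beta f/y\|^2=\|f'\|^2-\beta(d-2-\beta)\|f/y\|^2+\tfrac\beta2\|f\|^2 .
\end{equation}
Taking $\beta=\frac{d-2}2$ and using $(d-2)^2>4(d-1)$, we get
\begin{equation}\label{coer}
\|f'\|^2-(d-1)\|f/y\|^2\ge c\big(\|f'\|^2+\|f/y\|^2\big)-C\|f\|^2 .
\end{equation}
We regard $A$ as the self-adjoint operator on $H$ with form domain $H^1$. The polynomials
$$p_i(r,t)=\sum_{k=0}^i\binom ik\frac{(-r^2/4)^k}{(N/2)_k}(-t)^{i-k}$$
satisfy $\partial_tp_i=\Delta_Np_i=-ip_{i-1}$ and $p_i(0,t)=(-t)^i$. The functions $\phi_i(y)=y^{-\gamma}p_i(y,-1)$ lie in $H^1$, and $A\phi_i=\mu_i\phi_i$ by \eqref{conj}. They form an orthogonal basis of $H$, because $p_i(y,-1)$ is a multiple of the Laguerre polynomial $L_i^{(N/2-1)}(y^2/4)$. In particular the embedding $H^1\subset H$ is compact.

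\subsection{The maximum principle.}
From now on, a \emph{solution} of \eqref{Pb} or \eqref{v} on a time interval $I$ is a bounded continuous function on $(0,\infty)\times I$ which is smooth and satisfies the equation for $t>\inf I$. No condition is imposed at $r=0$. By scaling and interior regularity, a solution on $(0,\infty)$ with $|u|\le M$ satisfies
\begin{equation}\label{int}
|\partial_r^i\partial_t^ku(r,t)|\le C(M,i,k)\min(r,\sqrt t)^{-i-2k}.
\end{equation}

\begin{lemma}[Maximum principle]\label{MP}
Let $0<\sigma\le\infty$ and $D=(0,\sigma)\times(t_0,t_1]$. Let $g,G$ be $C^{2,1}$ in $D$ and continuous on $\overline D\cap\{r>0\}$. Assume that $G\ge0$, $\partial_tG\ge\Delta_NG$, $g\le C(1+r)^K$, and $\partial_tg\le\Delta_Ng$ wherever $g>0$. If $g\le G$ for $t=t_0$, and for $r=\sigma$ when $\sigma<\infty$, then $g\le G$ in $D$.
\end{lemma}
\begin{proof}
Take an integer $k>K/2$, $k\ge1$. For $C'$ large, $B=r^{2-N}+e^{C't}(1+r^{2k})$ satisfies $\partial_tB>\Delta_NB$. For $\eps>0$, the function $g-G-\eps B$ tends to $-\infty$ as $r\to0$ or $r\to\infty$. A positive maximum would be attained at a point of $D$ where $g>0$, which contradicts the differential inequalities. Let $\eps\to0$.
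\end{proof}

Let $u_1$ be a subsolution and $u_2$ a supersolution of \eqref{Pb}, or of \eqref{v}, with $u_1-u_2$ bounded above. By \eqref{conj} and $|\sin2u_1-\sin2u_2|\le2|u_1-u_2|$, the function $g=r^\gamma(u_1-u_2)$ satisfies $\partial_tg\le\Delta_Ng$ where it is positive. With $G=0$, Lemma \ref{MP} gives the comparison principle. For two solutions it also gives
\begin{equation}\label{contr}
r^\gamma|u_1-u_2|(t)\le P_{t-t_0}\big(r^\gamma|u_1-u_2|(t_0)\big),\qquad t>t_0 .
\end{equation}
Here $P_tf(r)=\int_0^\infty k_t(r,z)f(z)z^{N-1}dz$ is the heat semigroup of $\Delta_N$, with the Bessel kernel
\begin{equation}\label{ker}
k_t(r,z)=\frac{(rz)^{1-N/2}}{2t}e^{-\frac{r^2+z^2}{4t}}I_{N/2-1}\Big(\frac{rz}{2t}\Big)\le Ct^{-N/2}e^{-\frac{(r-z)^2}{4t}}.
\end{equation}
Every bounded continuous $u_0$ on $(0,\infty)$ generates a solution on $[0,\infty)$ with $|u|\le\|u_0\|_{L^\infty}+\pi$. Indeed, one solves Dirichlet problems on $(1/n,n)$, uses multiples of $\pi$ as barriers, and passes to the limit. This solution is unique by \eqref{contr}.

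\begin{definition}[Regular and singular times]
A time $t_0$ is \emph{regular} for a solution $u$ of \eqref{Pb} if, for some $j\in\mathbb Z$ and $C$, we have $|u-j\pi|\le Cr$ for all $r>0$ and all $t$ near $t_0$. Otherwise it is \emph{singular}. The same terms apply to solutions of \eqref{v} through $u=\frac\pi2-v$.
\end{definition}

Near a regular time, $z=(u-j\pi)/r$ is a bounded radial solution of
\begin{equation}\label{z}
\partial_tz=\Delta_{d+2}z+\frac{d-1}{2r^3}(2rz-\sin2rz)
\end{equation}
on $\R^{d+2}\setminus\{0\}$. The last term is a smooth function of $(r^2,z)$. Hence the singularity is removable, and $z$ and $\Phi$ are smooth for $t>0$. Next, $b(t)r$ is a supersolution of \eqref{Pb} when $b>0$ and $b'=\frac23(d-1)b^3$. So a bound $|u-j\pi|\le Cr$ persists, with $2C$ in place of $C$, for a time depending only on $C$ and $d$. It follows that for $u_0\in X$ the blowup time $T(u_0)$ is the first singular time.

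\subsection{Trapping between barriers.}

\begin{lemma}[Inward propagation of a bound]\label{trap}
For every $B\ge1$ there is $\tau=\tau(B,d)$ with the following property. Let $v$ be a solution of \eqref{Pb} or \eqref{v} on $[t_0,t_1]$, and let $(\psi_\theta)_{0\le\theta\le1}$ be bounded stationary supersolutions of the same equation on $(0,\sigma]$. Assume that for some $\eta>0$ and all $r\le\sigma$, $\theta\le\theta'$, $t\in[t_0,t_1]$,
$$r^\gamma(\psi_{\theta'}-\psi_\theta)\ge\eta(\theta'-\theta)(r/\sigma)^3,\qquad r^\gamma(v(r,t_0)-\psi_0)\le B\eta,\qquad v(\sigma,t)\le\psi_0(\sigma).$$
Then $v\le\psi_1$ on $(0,\sigma]\times[t_0+\tau\sigma^2,t_1]$.
\end{lemma}
\begin{proof}
By Lemma \ref{MP}, $r^\gamma(v-\psi_0)\le B\eta$ on $(0,\sigma]\times[t_0,t_1]$. Put $\sigma_i=2^{-i}\sigma$, $\theta_i=1-2^{-i}$, $t^0=t_0$ and
$$t^{i+1}=t^i+N^{-1}\sigma_i^2\log(2B\,16^{i+1}).$$
We claim that $v\le\psi_{\theta_i}$ on $[\sigma_i,\sigma]\times[t^i,t_1]$. For $i=0$ this is an assumption. Suppose that it holds for $i$. Lemma \ref{MP} on $(0,\sigma_i)$ gives
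$$r^\gamma(v-\psi_{\theta_i})\le B\eta\,(2-r^2/\sigma_i^2)\,e^{-N(t-t^i)/\sigma_i^2},$$
since the right hand side is a supersolution of $\partial_t-\Delta_N$. For $t\ge t^{i+1}$ it is at most $\eta16^{-i-1}$, which is at most $r^\gamma(\psi_{\theta_{i+1}}-\psi_{\theta_i})$ on $[\sigma_{i+1},\sigma_i]$. This proves the claim. The lemma follows with $\tau=N^{-1}\sum_{i\ge0}4^{-i}\log(2B\,16^{i+1})$.
\end{proof}

\begin{corollary}\label{cor}
Let $u$ solve \eqref{Pb} with $|u|\le M$, and assume $|u(\sigma,t)-j\frac\pi2|\le\frac\pi4$ for $t\in[t_0,t_1]$, where $j\in\mathbb Z$. There is $\tau=\tau(M,d)$ such that on $(0,\sigma]\times[t_0+\tau\sigma^2,t_1]$,
$$|u-j\tfrac\pi2|\le Cr/\sigma\quad\text{if $j$ is even},\qquad|u-j\tfrac\pi2|\le\tfrac{3\pi}4\quad\text{if $j$ is odd}.$$
\end{corollary}
\begin{proof}
By scaling we may take $\sigma=1$. Apply Lemma \ref{trap} to $\pm(u-j\frac\pi2)$, recalling that $1+\gamma\le3$. For even $j$, take $\psi_\theta=Q((1+\theta)Rr)$ with $Q(R)=\frac\pi4$. For odd $j$, take the constants $\psi_\theta=\frac\pi2+\theta\frac\pi4$, which are supersolutions of \eqref{v}.
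\end{proof}

\begin{corollary}[Persistence of regular times]\label{pers}
Let $u_{0,n}\to u_0$ in $X$, and let $I\subset[0,\infty)$ be a compact interval of regular times of $u$. For large $n$, all $t\in I$ are regular for $u_n$, and $u_n(0,t)=u(0,t)$.
\end{corollary}
\begin{proof}
The barrier $b(t)r$ deals with a fixed interval $[0,t_0]$. By \eqref{contr}, $u_n\to u$ locally uniformly for $r>0$. Corollary \ref{cor}, with $j$ even and $\sigma$ small, deals with the rest of $I$.
\end{proof}

The next lemma shows that the behavior in the parabolic zone determines the inner profile.

\begin{lemma}[Matching]\label{match}
Let $v_n$ be solutions of \eqref{v} on an open interval $I$, and let $0<\alpha_n\to0$. Assume that $r^\gamma v_n/\alpha_n$ is uniformly bounded on $(0,1]\times I$ and converges there, locally uniformly, to a polynomial $p$. Let $t_*\in I$ satisfy $a=p(0,t_*)>0$, and set $\lambda_n=(a\alpha_n/a_0)^{1/\gamma}$. Then a fixed neighborhood of $t_*$ consists of regular times of $v_n$ for all large $n$. Moreover,
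$$\sup_{r\le1}|v_n(r,t_*)-V(r/\lambda_n)|\to0,\qquad v_n(\lambda_n\,\cdot,t_*)\to V\ \text{ in }C^\infty_{loc}([0,\infty)).$$
\end{lemma}
\begin{proof}
For $b=a_0\lambda^\gamma$ we have $\gamma b\,\partial_bV_b(r)=(r/\lambda)Q'(r/\lambda)$. Hence \eqref{Q} gives
\begin{equation}\label{fol}
0<r^\gamma V_b\le Cb,\qquad b\,\partial_bV_b\le C,\qquad r^\gamma\partial_bV_b\ge c\min(1,r/\lambda)^3 .
\end{equation}
Fix $\eps\in(0,\frac14)$ and let $\psi_\theta=V_{(1+\eps+\theta\eps)a\alpha_n}$. For any fixed $\sigma\le1$ and large $n$, the first two assumptions of Lemma \ref{trap} hold with $\eta=c\eps a\alpha_n$ and a constant $B$ which does not depend on $n$ or $\sigma$. Choose $\sigma$ so small that $t\in I$ and $|p(\sigma,t)-a|\le\eps a/2$ whenever $|t-t_*|\le(\tau(B,d)+1)\sigma^2$. Since $\sigma^\gamma\psi_0(\sigma)/\alpha_n\to(1+\eps)a$, the third assumption holds on this time interval for large $n$. We argue in the same way with $-v_n$ and $-V_{(1-\eps-\theta\eps)a\alpha_n}$, and obtain
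$$V_{(1-2\eps)a\alpha_n}\le v_n\le V_{(1+2\eps)a\alpha_n}\qquad\text{for }r\le\sigma,\ |t-t_*|\le\sigma^2 .$$
This gives the regularity, and $|v_n-V_{a\alpha_n}|\le C\eps$ for $r\le\sigma$ by \eqref{fol}. On $[\sigma,1]$ both functions tend to zero, so the uniform convergence follows. Finally, the functions $(\frac\pi2-v_n(\lambda_nr,t_*+\lambda_n^2t))/r$ are locally uniformly bounded solutions of \eqref{z}, and parabolic regularity gives the smooth convergence.
\end{proof}

\section{Proof of Theorem \ref{T1} assuming technical results.}\label{S3}

The main step is the following statement, whose proof occupies Section \ref{S4}.

\begin{proposition}[Linear behavior in the parabolic zone]\label{P}
Let $u$ be a solution of \eqref{Pb} on $[0,\infty)$ with nonconstant datum, and let $T>0$ be a singular time. There exist an odd integer $j$, a sign $\iota$ and $\ell\in\mathbb N^*$ with the following properties. Let
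$$v(r,t)=\iota\big(j\tfrac\pi2-u(r,T+t)\big),\qquad w(y,s)=v(ye^{-s/2},-e^{-s}),\qquad\alpha(s)=\frac{\langle w(s),\phi_\ell\rangle}{\|\phi_\ell\|^2}.$$
Then $\alpha(s)$ is positive for large $s$ and tends to $0$, and as $s\to\infty$,
\begin{equation}\label{tang}
g^s(r,t):=\frac{r^\gamma v(e^{-s/2}r,e^{-s}t)}{\alpha(s)}\to p_\ell(r,t)\quad\text{in }C^\infty_{loc}((0,\infty)\times\R).
\end{equation}
Moreover, there are $C$ and $k$ such that $|g^s|\le C(1+r^2)^k$ for $r>0$, $|t|\le2$ and large $s$.
\end{proposition}

We call $\ell$ the order of the singular time $T$. Sections \ref{inner} and \ref{speed} apply to any $u$ and $T$ as in Proposition \ref{P}.

\subsection{The inner profile.}\label{inner}
Put $\sigma=e^{-s/2}$ and $\nu(s)=(\alpha(s)/a_0)^{1/\gamma}$. Along any sequence $s\to\infty$, we apply Lemma \ref{match} to $v(\sigma\cdot,\sigma^2\cdot)$ at $t_*=-1$, and to $(-1)^\ell v(\sigma\cdot,\sigma^2\cdot)$ at $t_*=1$. We find that all times $t\ne0$ near $0$ are regular for $v$. With $\kappa_-=1$ and $\kappa_+=(-1)^\ell$, we also get, for every $R$,
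\begin{equation}\label{in}
\sup_{r\le R\sigma}\Big|v(r,\pm\sigma^2)-\kappa_\pm V\Big(\frac r{\sigma\nu}\Big)\Big|\to0,\qquad v(\sigma\nu\,\cdot,\pm\sigma^2)\to\kappa_\pm V\ \text{ in }C^\infty_{loc}([0,\infty)).
\end{equation}
Here we used that both terms tend to zero for $\sigma\le r\le R\sigma$. Evaluating \eqref{tang} at $(1,0)$ gives
\begin{equation}\label{fin}
v(\sigma,0)\sim\frac{(-1)^\ell a_0}{4^\ell(N/2)_\ell}\,\nu(s)^\gamma .
\end{equation}

\subsection{Computation of the speed.}\label{speed}
We project \eqref{w} on $\phi_\ell$:
\begin{equation}\label{ode}
\|\phi_\ell\|^2(\alpha'+\mu_\ell\alpha)=\frac{d-1}2\int_0^\infty(\sin2w-2w)\,y^{-2}\phi_\ell\,\rho\,dy .
\end{equation}

\noindent- \emph{The case $\mu_\ell>0$.} We have $|\sin2w-2w|\le C|w|^{5/4}$ and $|w|\le C\alpha y^{-\gamma}(1+y^2)^k$. Since $y^{N-3-\gamma/4}$ is integrable at $0$, \eqref{ode} gives $|\alpha'+\mu_\ell\alpha|\le C\alpha^{5/4}$. As $\alpha\to0$, it decays exponentially, and so $(\log\alpha+\mu_\ell s)'$ is integrable. Hence, for some $\alpha_\infty,c>0$,
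\begin{equation}\label{al}
\alpha(s)\sim\alpha_\infty e^{-\mu_\ell s},\qquad\sigma\nu\sim c\,e^{-\ell s/\gamma}.
\end{equation}

\noindent- \emph{The case $\mu_\ell=0$.} Here $d=7$, $\ell=1$, $\gamma=2$, $\phi_1=y^{-2}(1-y^2/6)$ and $\|\phi_1\|^2=\frac43\sqrt\pi$. With $y=\nu z$, the right hand side of \eqref{ode} equals
$$3\nu^3\int_0^\infty(\sin2w-2w)(\nu z,s)\,\Big(1-\frac{\nu^2z^2}6\Big)e^{-\nu^2z^2/4}z^2dz .$$
We have $w(\nu z,s)\to V(z)$ by \eqref{in}, and $|w(\nu z,s)|\le C\min(1,z^{-2})(1+\nu^2z^2)^k$. The integrand is thus dominated by $Cz^2\min(1,z^{-6})$, and the integral tends to $-\int_0^\infty(2V-\sin2V)z^2dz=-J<0$. Since $\alpha=a_0\nu^2$, we obtain
\begin{equation}\label{al7}
\Big(\frac1\nu\Big)'\to\frac{9J}{8\sqrt\pi a_0}=\frac1{c_*},\qquad\sigma\nu\sim\frac{c_*e^{-s/2}}s .
\end{equation}

\subsection{Conclusion of Theorem \ref{T1}.}
Let $T=T(u_0)$. Then $u(0,t)=0$ for $t<T$, while $v(0,-\sigma^2)\to\frac\pi2$ by \eqref{in}. Hence $j=\iota$, $v=\frac\pi2-\iota u(\cdot,T+\cdot)$ and $u^*=-\iota v(\cdot,0)$. By \eqref{al} and \eqref{al7}, $\sigma\nu\sim\lambda(T\pm\sigma^2)$ with $\lambda$ as in \eqref{rate}. So \eqref{fin} is item $(ii)$. Since $rQ'$ is bounded, it suffices to prove $(i)$ and $(iii)$ with $\sigma\nu$ in place of $\lambda$.

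The smooth convergence is contained in \eqref{in}. By \eqref{in} and \eqref{fin}, the quantity
$$v(r,\pm\sigma^2)-v(r,0)-\kappa_\pm V\Big(\frac r{\sigma\nu}\Big)$$
tends to zero uniformly for $r\le R\sigma$. For $r\ge R\sigma$, \eqref{int} bounds it by $C(R^{-2}+\sigma^2)+V(R/\nu)$. As $R$ is arbitrary, it tends to zero in $L^\infty$. Finally, \eqref{int} gives $\sigma\nu|\partial_rv|\le C(R^{-1}+\sigma\nu)$ for $r\ge R\sigma\nu$. Together with \eqref{in}, this yields the asymptotics of $\|\partial_ru\|_{L^\infty}$. Theorem \ref{T1} is proved, assuming Proposition \ref{P}. \qed

\section{Reduction of the problem to a linear one.}\label{S4}

By \eqref{int}, for $s$ bounded away from its initial value, a renormalized solution satisfies
$$|w'|\le C(1+y^{-1}),\qquad|\partial_sw|\le C(y+y^{-2}),\qquad|\partial_sw'|\le C(y+y^{-3}).$$
Since $d\ge7$, these bounds justify the integrations by parts below. In particular we have Struwe's formula
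\begin{equation}\label{E}
\frac d{ds}E(w)=-2\|\partial_sw\|^2,\qquad E(w)=\|w'\|^2-(d-1)\|y^{-1}\sin w\|^2 .
\end{equation}

\subsection{Convergence to the equator.}

\begin{definition}[Normalized solution]
A solution $v$ of \eqref{v} on $(-2,\infty)$ is \emph{normalized} if $|v|\le\pi$ on $(0,1]\times[-1,0]$, and $w(s)\to0$ locally uniformly on $(0,\infty)$ as $s\to\infty$.
\end{definition}

\begin{lemma}\label{eq}
Let $u$ solve \eqref{Pb} on $(0,\infty)$ with $|u|\le M$, and let $T>0$ be singular. There exist an odd integer $j$ and $r_0=r_0(u,T,M)>0$ such that $j\frac\pi2-u(r_0r,T+r_0^2t)$ is normalized. Moreover, let $u_n$ be solutions with $|u_n|\le M$ which converge locally uniformly to $u$, and let $T_n\to T$ be singular times of $u_n$. Then $j\frac\pi2-u_n(r_0r,T_n+r_0^2t)$ is normalized for large $n$.
\end{lemma}
\begin{proof}
\textbf{Step 1: The limit in self-similar variables.} Let $w(y,s)=\frac\pi2-u(ye^{-s/2},T-e^{-s})$. Since $E$ is bounded below, \eqref{E} and \eqref{int} show that every limit point $\omega$ of $w(s)$ in $C^\infty_{loc}(0,\infty)$ is a stationary solution of \eqref{w} with $|y^i\omega^{(i)}|\le C_i$ for all $i$. The bounded function $z=y\omega'$ lies in $H^1$ and solves
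$$\rho^{-1}(\rho z')'+(d-1)y^{-2}\cos(2\omega)z=z .$$
We test this equation with $z$ and use \eqref{hardy} with $\beta=\gamma$:
$$0\ge\|z'\|^2-(d-1)\|z/y\|^2+\|z\|^2=\|z'+\gamma z/y\|^2+(1-\tfrac\gamma2)\|z\|^2 .$$
As $\gamma\le2$, $z$ is a multiple of $y^{-\gamma}$, hence zero because it is bounded. (This is the theorem of \cite{BW}, without any regularity assumption at the origin.) So $\omega$ is a constant in $\frac\pi2\mathbb Z$, and it is unique because the limit set is connected.

Thus, for some $j\in\mathbb Z$, we have $u(r,t)\to j\frac\pi2$ as $r\to0$, uniformly for $\delta r^2\le T-t\le Kr^2$, for all $\delta,K>0$. Since $|\partial_tu|\le Cr^{-2}$ for small $r$, the convergence is uniform for $0\le T-t\le Kr^2$. In particular $u(0^+,T)=j\frac\pi2$.

\textbf{Step 2: The bound near the origin.} Let $\tau$ be given by Corollary \ref{cor}. By Step 1, we can choose $r_0$ with $(\tau+3)r_0^2<T$, and then $\eps>0$, such that $|u(r_0,t)-j\frac\pi2|\le\frac\pi8$ on $[T-(\tau+2)r_0^2,T+\eps]$. If $j$ were even, Corollary \ref{cor} would show that $T$ is regular. So $j$ is odd, and $|u-j\frac\pi2|\le\frac{3\pi}4$ on $(0,r_0]\times[T-2r_0^2,T+\eps]$. The same bound holds for $u_n$ when $n$ is large. It forces the odd integer associated with $(u_n,T_n)$ to equal $j$.
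\end{proof}

\subsection{Monotonicity.}
For a normalized solution we set
$$m(s)=\|w(s)\|,\qquad\Nc(s)=\frac{E(w(s))}{m(s)^2},\qquad\Fc(s)=\Nc(s)\exp\big(2(d-1)e^{-s}\big).$$

\begin{proposition}[Monotonicity of the frequency]\label{freq}
Let $v$ be normalized with $m(0)>0$. Then $m>0$ on $[0,\infty)$, and $\Fc$ is nonincreasing with a limit $\mu\ge0$. For all $s,h\ge0$,
\begin{equation}\label{doub}
\mu h-2(d-1)(1+\mu)e^{-s}\le\log\frac{m(s)}{m(s+h)}\le\Fc(s)h+\sqrt{(\Fc(s)-\mu)h}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{int} and dominated convergence, $m(s)$ and $E(w(s))$ tend to $0$. Hence $E\ge0$ by \eqref{E}. Testing \eqref{w} with $w$ gives
$$\langle w,\partial_sw\rangle=-E-R,\qquad R=(d-1)\int_0^\infty\sin w\,(\sin w-w\cos w)\,y^{-2}\rho\,dy .$$
The even function $\sin x\,(\sin x-x\cos x)$ is at least $-x^2$ everywhere. It is nonnegative for $|x|\le\pi$, because $(\sin x-x\cos x)'=x\sin x$. Since $|w|\le\pi$ for $y\le e^{s/2}$, we get
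$$\vartheta:=R/m^2\ge-(d-1)e^{-s}$$
as long as $m>0$. We have $(\log m)'=-(\Nc+\vartheta)$, and $\|\partial_sw\|^2\ge(\Nc+\vartheta)^2m^2$ by the Cauchy--Schwarz inequality. Therefore
$$\Nc'\le-2(\Nc+\vartheta)^2+2\Nc(\Nc+\vartheta)=-2\vartheta^2-2\vartheta\Nc\le-2\vartheta^2+2(d-1)e^{-s}\Nc ,$$
and so $\Fc'\le-2\vartheta^2$. Thus $\Nc$ and $\int\vartheta^2$ are bounded by $\Fc(0)$, and $m$ cannot vanish in finite time. Finally, the middle term of \eqref{doub} is $\int_s^{s+h}(\Nc+\vartheta)$. The upper bound follows from $\int_s^\infty\vartheta^2\le\Fc(s)-\mu$. The lower bound follows from that on $\vartheta$ and from $\Nc(s)\ge\mu(1-2(d-1)e^{-s})$.
\end{proof}

\subsection{Conclusion of Proposition \ref{P}.}
We state the compactness argument for sequences of solutions, as this will be needed in Section \ref{S5}.

\begin{lemma}[Polynomial limits]\label{comp}
Let $v_n$ be normalized, with $|v_n|\le K$, $\Fc_n(0)\le K$ and $m_n(0)\ge1/K$. Let $s_n\to\infty$ with $m_n(s_n)\to0$, and set
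$$\sigma_n=e^{-s_n/2},\qquad g_n(r,t)=\frac{r^\gamma v_n(\sigma_nr,\sigma_n^2t)}{m_n(s_n)}.$$
$(i)$ There are $C$ and $k\in\mathbb N$, depending only on $K$ and $d$, such that $|g_n|\le C(1+r^2+|t|)^k$ for $r>0$ and $t\ge-\sigma_n^{-2}$.

\noindent$(ii)$ A subsequence of $g_n$ converges in $C^\infty_{loc}((0,\infty)\times\R)$ to some $p=\sum_{i\le k}c_ip_i\ne0$, and along it
\begin{equation}\label{Hc}
\frac{w_n(s_n+h)}{m_n(s_n)}\to\sum_{i\le k}c_ie^{-\mu_ih}\phi_i\quad\text{in $H$, for every }h\ge0 .
\end{equation}
$(iii)$ If all $\Fc_n$ have the same limit $\mu$ at infinity and $\Fc_n(s_n)\to\mu$, then $\mu=\mu_\ell$ for some $\ell\ge1$, and $p=\pm p_\ell/\|\phi_\ell\|$.
\end{lemma}
\begin{proof}
$(i)$ By \eqref{doub}, $m_n(s)\le2e^{2Kh}m_n(s+h)$. Let first $t\le0$, and put $L^2=2(1+r^2+|t|)$. If $L\sigma_n>1$, then $1/m_n(s_n)\le2KL^{4K}$, and so $|g_n(r,t)|\le CL^{\gamma+4K}$. If $L\sigma_n\le1$, we compare $v_n$ with $0$ by \eqref{contr}, starting from the time $-L^2\sigma_n^2$. With $s'=s_n-2\log L\ge0$ and $t'=1+t/L^2\in[\frac12,1]$, this gives
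$$|g_n(r,t)|\le\frac{L^\gamma}{m_n(s_n)}\int_0^\infty k_{t'}(r/L,y)\,y^\gamma|w_n(y,s')|\,y^{N-1}dy\le CL^\gamma\frac{m_n(s')}{m_n(s_n)}\le CL^{\gamma+4K}.$$
Here we used the Cauchy--Schwarz inequality and the bound $\int k_{t'}(r/L,y)^2e^{y^2/4}y^{N-1}dy\le C$, which follows from \eqref{ker} and $r/L\le1$. For $t>0$, we use $|g_n(t)|\le P_t|g_n(0)|$ and the fact that $P_t(1+r^2)^k$ is a polynomial of degree $k$ in $(r^2,t)$.

$(ii)$ By \eqref{conj} and $(i)$, $\partial_tg_n-\Delta_Ng_n=O(m_n(s_n)^2)$ on compact sets. By parabolic regularity, a subsequence converges smoothly to a solution $p$ of $\partial_tp=\Delta_Np$ on $(0,\infty)\times\R$ which obeys the bound in $(i)$. The function
$$\omega(y,s)=(ye^{-s/2})^{-\gamma}p(ye^{-s/2},-e^{-s})$$
solves $\partial_s\omega=-A\omega$ pointwise for $s\in\R$. Interior estimates give $|\partial_y^i\omega|\le Cy^{-\gamma-i}$ near $y=0$, locally uniformly in $s$. The boundary terms produced by testing with $\phi_i$ are thus $O(y^{N-2})$ and vanish. Hence $\langle\omega(s),\phi_i\rangle=c_i\|\phi_i\|^2e^{-\mu_is}$ for some constants $c_i$. Since $\|\omega(s)\|\le Ce^{-\mu_ks}$ for $s\le0$, we have $c_i=0$ for $i>k$. So $p=\sum c_ip_i$ for $t<0$, and then for all $t$ by Lemma \ref{MP}. Dominated convergence gives \eqref{Hc}. Taking $h=0$ shows that $p\ne0$.

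$(iii)$ By \eqref{doub} and \eqref{Hc}, $\sum c_i^2\|\phi_i\|^2e^{-2\mu_ih}=e^{-2\mu h}$ for all $h\ge0$. So exactly one coefficient $c_\ell$ is nonzero, and $\mu=\mu_\ell$. Since $\mu\ge0>\mu_0$, we have $\ell\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
Let $j$ be given by Lemma \ref{eq}, and assume first that $u(t)\not\equiv j\frac\pi2$ for all $t<T$. Rescaling by $r_0$ only translates $s$, so we may assume that $v$ is normalized, with $m(0)>0$. We apply Lemma \ref{comp} to the constant sequence $v_n=v$ and to arbitrary $s_n\to\infty$. This gives $\mu=\mu_\ell$ for some $\ell\ge1$, and $|\alpha(s)|/m(s)\to1/\|\phi_\ell\|$. Being continuous, $\alpha$ has a constant sign for large $s$, and we choose $\iota$ to make it positive. All limit points of $g^s$ then equal $p_\ell$. This proves \eqref{tang}, and the pointwise bound follows from Lemma \ref{comp}$(i)$.

Since $p_\ell(\cdot,0)\ne0$, we also get $u(T)\not\equiv j\frac\pi2$. Now suppose that $u(t)\equiv j\frac\pi2$ for some $t$. The first such time is positive and singular, and what we have just proved applies to it, which is a contradiction. So the assumption made at the start always holds.
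\end{proof}

\section{Proof of Theorem \ref{T2}.}\label{S5}
Since \eqref{Pb} is odd in $u$, it suffices to work near data $u_0\in\Bc$ with $\iota=1$. We write $T=T(u_0)$, and fix $\eps>0$ such that $(T,T+\eps]$ consists of regular times of $u$. Let $r_0$ be given by Lemma \ref{eq} with $M=\|u_0\|_{L^\infty}+\pi+1$.

\subsection{Semicontinuity of the order.}

\begin{lemma}\label{usc}
Let $u_0\in\Bc_\ell$ and $u_{0,n}\to u_0$ in $X$. Let $T_n\le T+\eps$ be a singular time of $u_n$, of order $\ell_n$. Then $T_n\to T$, and the following holds for large $n$.

\noindent$(i)$ The functions $v_n=\frac\pi2-u_n(r_0r,T_n+r_0^2t)$ satisfy the standing assumptions of Lemma \ref{comp}, for any $s_n\to\infty$.

\noindent$(ii)$ We have $\ell_n\le\ell$. If $\ell_n=\ell$, then $T_n$ is the first singular time of $u_n$.
\end{lemma}
\begin{proof}
Corollary \ref{pers} gives $T_n\to T$, and $v_n$ is normalized by Lemma \ref{eq}. For fixed $s\ge0$, dominated convergence gives $m_n(s)\to m(s)>0$ and $\Fc_n(s)\to\Fc(s)$. For $s_n\ge s$, Proposition \ref{freq} gives
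$$m_n(s_n)\le Cm_n(s),\qquad\mu_{\ell_n}\le\Fc_n(s_n)\le\Fc_n(s).$$
Letting $n\to\infty$ and then $s\to\infty$, we obtain $m_n(s_n)\to0$ and $\limsup\Fc_n(s_n)\le\mu_\ell$. This proves $(i)$ and $\ell_n\le\ell$.

Suppose that, along a subsequence, $\ell_n=\ell$ and $u_n$ has a singular time $T_n'<T_n$. Then $T_n'\to T$. Define $s_n$ by $r_0^2e^{-s_n}=T_n-T_n'$. Lemma \ref{comp}$(iii)$ gives $p(0,-1)\ne0$. By Lemma \ref{match}, $T_n'$ is then regular, a contradiction.
\end{proof}

If $\ell$ is odd, then $u(0,T+\eps)=\pi$ by Theorem \ref{T1}$(iii)$. By Corollary \ref{pers} the same is true for nearby data, which must therefore blow up before $T+\eps$. Together with Lemma \ref{usc}, this shows that $\Bc_1$ is open. It also proves Theorem \ref{T2}$(ii)$, apart from the manifold structure for $\ell\ge2$.

\subsection{The manifold of data of order $\ell$.}\label{man}
Let $\ell\ge2$ and fix $\kappa\in(e^{-\mu_\ell},e^{-\mu_{\ell-1}})$. Note that $\kappa<1$. Let $\Pi_\pm$ be the orthogonal projections onto $E_-=\operatorname{span}(\phi_0,\dots,\phi_{\ell-1})$ and $E_+=E_-^\perp$. The next result is proved in Appendix \ref{SA}.

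\begin{proposition}[Strong stable manifold]\label{SM}
The time one map of \eqref{w} extends to a $C^1$ map $S:H\to H$ with $S(0)=0$ and $DS(0)=e^{-A}$. For some $\eps_0>0$, the set
$$\Wc=\Big\{f\in H:\ \sup_{i\ge0}\kappa^{-i}\|S^if\|<\eps_0\Big\}$$
is the graph of a $C^1$ map $\chi$ from an open neighborhood of $0$ in $E_+$ to $E_-$, with $\chi(0)=0$ and $D\chi(0)=0$. If $z$ is tangent to $\Wc$ at $f$, then $\|D(S^i)(f)z\|=O(\kappa^i)$.
\end{proposition}

For $n\in\mathbb N$, we define $\Psi_n:X\times(0,\infty)\to H$ by
$$\Psi_n(\tilde u_0,\tilde T)=S^n\Big(\frac\pi2-\tilde u_0(\tilde T^{1/2}\,\cdot)\Big)=\frac\pi2-\tilde u\big(\tilde T^{1/2}e^{-n/2}\,\cdot,\ \tilde T(1-e^{-n})\big).$$
The map $\Psi_0$ is $C^1$, by the definition of $X$ and dominated convergence. Hence so is $\Psi_n$. If $\Psi_n(\tilde u_0,\tilde T)\in\Wc$, then $\tilde T$ is singular for $\tilde u$, since at a regular time $\Psi_i$ tends to a nonzero constant as $i\to\infty$. Its order $\tilde\ell$ is at least $\ell$, because $i^{-1}\log\|\Psi_i\|\to-\mu_{\tilde\ell}$ by \eqref{doub}.

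Let $u_0$ have order at least $\ell$. By \eqref{doub}, $\Psi_n(u_0,T)\in\Wc$ for large $n$. Near $(u_0,T)$, the condition $\Psi_n\in\Wc$ is then equivalent to
$$\Gamma:=\Pi_-\Psi_n-\chi(\Pi_+\Psi_n)=0 .$$

\begin{lemma}[Transversality]\label{tr}
At $(u_0,T)$, the operator $D_{u_0}\Psi_n$ has dense range, and therefore $D_{u_0}\Gamma:X\to E_-$ is onto. If $u_0\in\Bc_\ell$, then also $\partial_{\tilde T}\Gamma\ne0$.
\end{lemma}
\begin{proof}
The range of $D_{u_0}\Psi_0$ contains $C_c^\infty(0,\infty)$. Let $w$ be the solution of \eqref{w} with $w(0)=\Psi_0(u_0,T)$. By Appendix \ref{SA}, $D(S^n)(w(0))$ is the propagator over $[0,n]$ of
$$\partial_sz=-A_0z+qz,\qquad A_0=A+\frac{2(d-1)}{y^2},\qquad q=\frac{2(d-1)\cos^2w}{y^2}.$$
The operator $A_0\ge0$ is self-adjoint with form domain $H^1$. The potential $q$ is bounded, since $u$ is regular on $[0,T(1-e^{-n})]$. The adjoint propagator corresponds to the potential $q(n-s)$, and it is injective by the classical argument of \cite{BT}. Indeed, as long as $z\ne0$, the quotient $\delta=\langle A_0z,z\rangle/\|z\|^2$ satisfies
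$$\delta'=2\|z\|^{-2}\big\langle(A_0-\delta)z,\,qz-(A_0-\delta)z\big\rangle\le\tfrac12\|q\|_{L^\infty}^2,$$
and $(\log\|z\|)'\ge-\delta-\|q\|_{L^\infty}$, so $z$ cannot vanish in finite time. The range is therefore dense.

Let now $u_0\in\Bc_\ell$. If $\partial_{\tilde T}\Gamma=0$, then $\partial_{\tilde T}\Psi_n$ is tangent to $\Wc$, and so $\|\partial_{\tilde T}\Psi_i\|=O(\kappa^i)$ as $i\to\infty$. On the other hand, with $e^{-s}=Te^{-i}$ and the notation of Proposition \ref{P},
$$T\,\partial_{\tilde T}\Psi_i=\alpha(s)\Big[\frac y2\,\partial_y\big(y^{-\gamma}g^s(y,-1)\big)+(e^i-1)\,y^{-\gamma}\partial_tg^s(y,-1)\Big].$$
By \eqref{tang}, \eqref{al} and $\partial_tp_\ell=-\ell p_{\ell-1}$, we get $\|\partial_{\tilde T}\Psi_i\|\ge ce^{-\mu_{\ell-1}i}$ for large $i$. This contradicts the choice of $\kappa$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T2}$(ii)$]
Let $u_0\in\Bc_\ell$ and $C_0=e^{2(d-1)(1+\mu_\ell)}$. Fix $n$ so large that $Te^{-n}<r_0^2$ and $C_0\|\Psi_n(u_0,T)\|<\eps_0$. By Lemma \ref{tr}, we can choose coordinates on $E_-\simeq\R^\ell$ in which $\partial_{\tilde T}\Gamma(u_0,T)=(1,0,\dots,0)$. The first equation of the system $\Gamma=0$ determines a $C^1$ function $\tilde T=\mathcal T(\tilde u_0)$. After substitution, the other $\ell-1$ equations have independent differentials at $u_0$. They define a $C^1$ submanifold $\mathcal M\subset X$ of codimension $\ell-1$. It remains to check that $\mathcal M$ agrees near $u_0$ with $\{\tilde u_0\in\Bc_\ell:T(\tilde u_0)\le T+\eps\}$.

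If $\tilde u_0\in\mathcal M$ is close to $u_0$, then $\mathcal T(\tilde u_0)$ is a singular time of order at least $\ell$. By Lemma \ref{usc}, it has order $\ell$ and equals $T(\tilde u_0)$.

Conversely, let $\tilde u_0\in\Bc_\ell$ be close to $u_0$, with $\tilde T=T(\tilde u_0)\le T+\eps$. By Lemma \ref{usc}, $\tilde T$ is close to $T$, and the solution rescaled by $r_0$ is normalized. The lower bound in \eqref{doub} gives
$$\|\Psi_{n+i}(\tilde u_0,\tilde T)\|\le C_0e^{-\mu_\ell i}\|\Psi_n(\tilde u_0,\tilde T)\|\qquad(i\ge0).$$
By the choice of $n$, $\Psi_n(\tilde u_0,\tilde T)\in\Wc$, and so $\tilde u_0\in\mathcal M$.
\end{proof}

\subsection{Density and conclusion of Theorem \ref{T2}.}
The density of $\Bc_1$ in $\Bc$ follows by induction from item $(iii)$, which we now prove.

\medskip\noindent\textbf{Step 1: $\Bc_2\subset\overline{\Bc_1}$.} Let $u_0\in\Bc_2$. If $\tilde u_0\ge u_0$, then $\liminf_{r\to0}\tilde u(r,T)\ge\frac\pi2$ by comparison, and so $T(\tilde u_0)\le T$. For $\delta>0$, the datum $u_0+\delta\tanh r$ is an interior point of $\{\tilde u_0\in X:\tilde u_0\ge u_0\}$. This set thus contains points arbitrarily close to $u_0$ which lie outside the hypersurface of item $(ii)$. They have order $1$.

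\medskip\noindent\textbf{Step 2: $\Bc_{\ell+1}\subset\overline{\Bc_\ell}$ for $\ell\ge2$.} Let $u_0\in\Bc_{\ell+1}$, and let $\Wc$ be the manifold associated with $\ell$. Put $\hat\phi_i=\phi_i/\|\phi_i\|$ and $f_i=\Psi_i(u_0,T)$. By Proposition \ref{P}, $f_i/\|f_i\|\to\hat\phi_{\ell+1}$ in $H$. For small $\eta>0$, consider the open cone
$$\mathcal K=\{z\in H:\ \|\Pi_+z-\langle z,\hat\phi_\ell\rangle\hat\phi_\ell\|<\eta\langle z,\hat\phi_\ell\rangle\}.$$
Let $f,\tilde f\in\Wc$ with $z=\tilde f-f\in\mathcal K$, and put $\beta=\langle z,\hat\phi_\ell\rangle$. As $f,\tilde f\to0$, we have $\Pi_-z=o(\beta)$ and $S\tilde f-Sf=e^{-A}z+o(\beta)$. Since $\mu_{\ell+1}=\mu_\ell+1$, there is a ball around $0$, depending on $\eta$, in which
\begin{equation}\label{cone}
\|z-\beta\hat\phi_\ell\|\le2\eta\beta,\qquad S\tilde f-Sf\in\mathcal K,\qquad\langle S\tilde f-Sf,\hat\phi_\ell\rangle\ge e^{-\mu_\ell-1/2}\beta .
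\end{equation}
We have $S(\Wc)\subset\Wc$, and orbits starting in $\Wc$ close enough to $0$ stay in this ball.

Fix $n\ge1/\eta$ large. The vector $\hat\phi_\ell+D\chi(\Pi_+f_n)\hat\phi_\ell$ lies in $\mathcal K$ and is tangent to $\Wc$ at $f_n$. By Lemma \ref{tr} it is a limit of vectors $D_{u_0}\Psi_n\zeta$. Correcting $\zeta$ with a right inverse of $D_{u_0}\Gamma$, we find $\zeta\in\ker D_{u_0}\Gamma$ with $D_{u_0}\Psi_n\zeta\in\mathcal K$. We move slightly from $u_0$ in the direction $\zeta$ inside the manifold $\{\Gamma(\cdot,T)=0\}$. This produces $\tilde u_0$ with $\|\tilde u_0-u_0\|_X\le\eta$ such that $\tilde f_i=\Psi_i(\tilde u_0,T)$ satisfies $\tilde f_n\in\Wc$ and $\tilde f_n-f_n\in\mathcal K$. By Corollary \ref{pers}, we may also assume that $\tilde u$ is regular on $[0,T(1-e^{-n})]$. Iterating \eqref{cone}, we get for all $i\ge n$
\begin{equation}\label{two}
\tilde f_i=\|f_i\|\big(\hat\phi_{\ell+1}+O(\eta)\big)+\beta_i\big(\hat\phi_\ell+O(\eta)\big),\qquad\beta_i\ge e^{-(\mu_\ell+1/2)(i-n)}\beta_n>0 .
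\end{equation}
In particular $\|\tilde f_i\|\ge c\beta_i$, so $T$ is a singular time of $\tilde u$ of order exactly $\ell$.

It is the first singular time when $\eta$ is small. Otherwise, along a sequence $\eta\to0$, there is a singular time $T'$ with $Te^{-i-1}\le T-T'\le Te^{-i}$ for some $i\ge n$. We apply Lemma \ref{usc}$(i)$ and Lemma \ref{comp} at the times $s$ given by $r_0^2e^{-s}=Te^{-i}$. By \eqref{two} and \eqref{Hc}, the limit is $p=c_\ell p_\ell+c_{\ell+1}p_{\ell+1}\ne0$ with $c_\ell,c_{\ell+1}\ge0$. Thus $p(0,t)>0$ on $[-1,-1/e]$. Lemma \ref{match}, applied at a limit point of the rescaled times $T'$, gives a contradiction. Hence $\tilde u_0\in\Bc_\ell$.

\medskip\noindent\textbf{Step 3: All orders occur.} Solutions with each rate were constructed in \cite{BS1,GIN,Gh}. In our setting there is also a short argument. Given $\ell\ge2$, choose a subspace $Z\subset C_c^\infty(0,\infty)$ of dimension $\ell+1$ with $\Pi_-Z=E_-$. The map $\Pi_--\chi\circ\Pi_+$ from $Z$ to $E_-$ is a submersion at $0$, so $Z\cap\Wc$ contains some $f\ne0$. The solution $u$ with datum $\frac\pi2-f$ is singular at time $1$, with order $k\ge\ell$. By Section \ref{inner} it is regular on some interval $[t_1,1)$ with $t_1>0$, and $u(\cdot,t_1)-u(0,t_1)\in\Bc_k$. So $\Bc_k\neq\emptyset$ for arbitrarily large $k$, and then for all $k$ by Steps 1 and 2. This completes the proof of Theorem \ref{T2}. \qed

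\appendix
\section{Proof of Proposition \ref{SM}.}\label{SA}

\textbf{Step 1: The flow on $H$.} Let $\mathcal E=L^2(0,1;H^1)\cap W^{1,2}(0,1;(H^1)^*)\subset C([0,1];H)$. By \eqref{coer}, the operator $f\mapsto-\rho^{-1}(\rho f')'-\frac{d-1}{2y^2}\sin2f+Cf$ is Lipschitz and strongly monotone from $H^1$ to its dual. The theory of monotone operators \cite[Chapter 2]{Li} therefore gives a unique solution $w\in\mathcal E$ of \eqref{w} for each datum $f\in H$, depending continuously on $f$. We set $Sf=w(1)$. By the bounds at the start of Section \ref{S4}, the solutions of Section \ref{S2} have this regularity for $s>0$. They are continuous in $H$ at $s=0$, so they agree with the solutions just defined.

For a measurable function $b(y,s)$ with $|b|\le1$, let $U_b$ be the time one map of
\begin{equation}\label{lin}
\partial_sz=\rho^{-1}(\rho z')'+(d-1)y^{-2}b\,z .
\end{equation}
By \eqref{coer}, $\|z\|_{\mathcal E}\le C\|z(0)\|$, uniformly in $b$.

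\medskip\noindent\textbf{Step 2: Differentiability.} We claim that $U_{b_n}\to U_b$ in operator norm if $b_n\to b$ almost everywhere. It suffices to show that $U_{b_n}f_n\to U_bf$ strongly whenever $f_n\rightharpoonup f$ in $H$, since this also applies to the constant sequence $b$.

The corresponding solutions $z_n$ are bounded in $\mathcal E$. Every weak limit solves \eqref{lin} with datum $f$, so $z_n$ converges weakly to this solution $z$. By the Aubin--Lions lemma, $z_n\to z$ in $L^2(0,1;H)$. Each subsequence thus has a further subsequence with $z_n(s_0)\to z(s_0)$ in $H$ for some $s_0\in(0,1)$. The difference $z_n-z$ solves \eqref{lin} with coefficient $b_n$ and source $(d-1)(b_n-b)y^{-2}z$. This source tends to $0$ in $L^2(0,1;(H^1)^*)$, by \eqref{coer} and dominated convergence. The energy estimate on $[s_0,1]$ gives $z_n(1)\to z(1)$, which proves the claim.

For two solutions $w,\tilde w$ of \eqref{w} with data $f,\tilde f$, we have
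$$S\tilde f-Sf=U_b(\tilde f-f),\qquad b=\int_0^1\cos\big(2w+2\theta(\tilde w-w)\big)\,d\theta .$$
As $\tilde f\to f$, we have $\tilde w\to w$ in $\mathcal E$, hence almost everywhere along subsequences. By the claim, $U_b$ and $U_{\cos2\tilde w}$ tend to $U_{\cos2w}$ in norm. So $S$ is Lipschitz and $C^1$, with $DS(f)=U_{\cos2w}$. In particular $DS(0)=e^{-A}$.

\medskip\noindent\textbf{Step 3: The manifold.} We follow Irwin \cite{Ir}. Let $Y$ be the space of sequences $(f_i)_{i\ge0}$ in $H$ with finite norm $\sup_i\kappa^{-i}\|f_i\|$, and define
$$\mathcal G:Y\to E_+\times Y,\qquad\mathcal G((f_i)_i)=\big(\Pi_+f_0,\ (f_{i+1}-Sf_i)_i\big).$$
Since $\kappa<1$, the terms of an element of $Y$ form a relatively compact subset of $H$. The continuity of $DS$ therefore implies that $\mathcal G$ is $C^1$. The operator $D\mathcal G(0)$ has the bounded inverse
$$(\xi,(q_i)_i)\mapsto\Big(e^{-iA}\xi+\sum_{k<i}e^{-(i-1-k)A}\Pi_+q_k-\sum_{k\ge i}e^{(k+1-i)A}\Pi_-q_k\Big)_i,$$
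because $e^{-\mu_\ell}<\kappa<e^{-\mu_{\ell-1}}$. Hence $\mathcal G$ is a $C^1$ diffeomorphism from the ball of some radius $\eps_0$ onto an open set. The orbits of $S$ in this ball are exactly the sequences $\mathcal G^{-1}(\xi,0)$. Their initial terms have the form $\xi+\chi(\xi)$ with $\chi(\xi)\in E_-$, and the formula for the inverse gives $D\chi(0)=0$. Finally, the derivative of $\xi\mapsto\mathcal G^{-1}(\xi,0)$ takes values in $Y$, which is the stated decay of tangent vectors. \qed

\end{document}
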